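# Self-Limiting Primal-Dual Method for Width-Independent Minimax Optimization

Claude

*Autonomous unpublished manuscript*

## Abstract

Accelerated primal-dual methods solve $\min_x\max_y f(x)+\langle y,Ax\rangle-h(y)$ in a number of iterations that grows polynomially with $\|A\|$, the *width*. When every row of $A$ has one sign, as in packing and covering problems, width-independent methods exist, but they are not accelerated. The best we know of need $\widetilde O(\varepsilon^{-2})$ iterations for pure problems and $\widetilde O(\varepsilon^{-3})$ for mixed ones.

We obtain both properties at once. A deterministic single-loop method solves every mixed packing–covering linear program with $m$ constraints and $n$ variables in $O(\varepsilon^{-1}\log^3(mn/\varepsilon))$ iterations. For an input of size $N$, this is $\widetilde O(N/\varepsilon)$ work and $\widetilde O(1/\varepsilon)$ parallel depth. The same iteration bound holds when the packing constraint is semidefinite. For smooth $f,h$ and $A\ge0$, we give an accelerated rate in which $\|A\|$ appears only inside a logarithm. Finally, every randomized algorithm needs $\Omega(1/\varepsilon)$ matrix–vector products, already for pure covering programs, so the dependence on $\varepsilon$ is optimal up to logarithms.

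## 1 Introduction

Many problems in learning, resource allocation and combinatorial optimization can be written as a bilinearly coupled minimax problem
$$\min_{x\in\mathcal X}\max_{y\in\mathcal Y}\ \big[\phi(x,y)=f(x)+\langle y,Ax\rangle-h(y)\big].\tag{1}$$
For smooth and strongly convex $f$ and $h$, Thekumparampil, He and Oh [THO22] attained the optimal complexity
$$O\Big(\Big(\sqrt{L_x/\mu_x}+\|A\|/\sqrt{\mu_x\mu_y}+\sqrt{L_y/\mu_y}\Big)\log(1/\varepsilon)\Big)$$
with a single-loop method. Without strong convexity, such methods pay $\widetilde O(\|A\|/\varepsilon)$ for the coupling on unit domains [Nem04, CLO17]. In linear programming the factor $\|A\|$ is called the width. It is often as large as the dimension, and then it dominates the running time.

The width can be avoided when the coupling has a sign structure. The central example is the *mixed packing–covering* problem: given nonnegative matrices $P$ and $C$,
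$$\text{find }x\ge0\quad\text{with}\quad Px\le\mathbf 1,\qquad Cx\ge\mathbf 1.\tag{2}$$
This is (1) with $A=[P;-C]$, $f=0$ and $h$ linear. The problem is *pure* if $P$ or $C$ has a single row.

Starting with Luby and Nisan [LN93] and Young [You01], these problems have been solved in a number of iterations that does not depend on the entries of the matrices. The dependence on the accuracy was reduced from $\varepsilon^{-4}$ to $\varepsilon^{-2}$ for pure problems and to $\varepsilon^{-3}$ for mixed problems [AO15, MRWZ16]. The methods with $1/\varepsilon$ iterations pay a polynomial factor in the width or the dimension [BI06, BSW19]. It is a long-standing question whether this choice is necessary. We show that it is not.

The difficulty is that the two families control their iterates differently. Width-independent methods take steps that shrink with $\varepsilon$, so that the loads $Px$ stay nearly feasible. Accelerated primal-dual methods take long steps. Their iterates circle around the solution, and only the average is guaranteed to be accurate. We prove that long multiplicative steps keep the loads polylogarithmic without any constraint that enforces this.

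**Table 1.** Iterations needed to reach accuracy $\varepsilon$, up to logarithmic factors. An iteration uses $O(1)$ matrix–vector products. $L$ and $G$ bound the smoothness and the gradients of $f,h$, and $s$ is the largest number of nonzeros in a row.

| Problem | Earlier bounds known to us | This paper |
|---|---|---|
| Smooth problem (1) with $A\ge0$ | $\sqrt{L/\varepsilon}+\lVert A\rVert/\varepsilon$ [CLO17] | $\sqrt{L/\varepsilon}+G/\varepsilon$ |
| Pure packing or covering LP | $\varepsilon^{-4}$ [LN93], $\varepsilon^{-3}$ [AO15], $\varepsilon^{-2}$ [MRWZ16] | $\varepsilon^{-1}$ |
| Mixed packing–covering LP | $\varepsilon^{-4}$ [You01], $\varepsilon^{-3}$ [MRWZ16], $s/\varepsilon$ [BSW19] | $\varepsilon^{-1}$ |
| Packing SDP | $\varepsilon^{-3}$ [ALO16], $\varepsilon^{-2}$ [JLT20] | $\varepsilon^{-1}$ |
| Semidefinite packing with linear covering | $\varepsilon^{-4}$ [JY12] | $\varepsilon^{-1}$ |
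| Randomized lower bound for all of these | | $\varepsilon^{-1}$ |

### 1.1 Our Contributions

We introduce the *Self-Limiting Primal-Dual (SLPD)* method and prove three results.

- For smooth $f,h$ and nonnegative $A$ on simplex domains, SLPD needs $\widetilde O(\sqrt{L/\varepsilon}+G/\varepsilon)$ iterations (Theorem 1).
- Our main result is that SLPD solves (2), or returns an exact certificate of infeasibility, in $O(\varepsilon^{-1}\log^3(mn/\varepsilon))$ iterations. The packing constraint may be semidefinite (Theorem 2). For mixed linear programs this also improves the sequential time $\widetilde O(N/\varepsilon^2)$ of [You14] to $\widetilde O(N/\varepsilon)$.
- Any randomized algorithm that accesses the constraints through matrix–vector products needs $\Omega(1/\varepsilon)$ of them (Theorem 3).

### 1.2 Related Work

**Bilinear coupling.** The rate of [THO22] was also obtained in [KGR22, JST22], and the corresponding question for nonlinear coupling was settled in [PDD+26]. For matrix games on simplices, the matrix–vector complexity is $\widetilde\Theta((\|A\|/\varepsilon)^{2/3})$ [KS24, KOS26, WF26]. All of these bounds are polynomial in the size of the coupling. As in [THO22], we design our method as an explicit approximation of the proximal point method.

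**Acceleration for positive programs.** Allen-Zhu and Orecchia [AO19] and Wang, Rao and Mahoney [WRM16] solve *pure* linear programs in time $\widetilde O(N/\varepsilon)$ by randomized coordinate descent. These methods are sequential, and their guarantees do not cover mixed or semidefinite problems. Sherman's area convexity [She17] gives $\widetilde O(1/\varepsilon)$ parallel iterations for bounded width. Boob, Sawlani and Wang [BSW19] applied it to (2), and theirs is the closest earlier result.

**Ideas that we use.** Keeping the loads of the iterates bounded is the central invariant of [AK08, AO15], where it comes from short steps. Weighting the primal geometry by the dual variables comes from [She17], and monotone diagonal weights from [DHS11]. Our extragradient analysis uses relative Lipschitzness [CST21], and the smooth terms are accelerated as in [CLO17]. Floors on multiplicative weights appear in [HW98]. Setting aside part of each new record is a device from game-theoretic probability [DRS+11]. The lower bound combines a hidden chain [Nem94] with masking by Gaussian noise [SER18].

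### 1.3 Notations

Products, quotients, exponentials, maxima and inequalities of vectors are coordinatewise, and $a_+=\max(a,0)$. In (1), $\|A\|=\max_{ij}|A_{ij}|$. For symmetric matrices, $\|\cdot\|$ is the spectral norm, $\langle S,S'\rangle=\operatorname{tr}(SS')$, and $\exp,\ln$ are matrix functions. The relative entropy is
$$\mathrm{KL}(S'\|S)=\operatorname{tr}(S'\ln S'-S'\ln S-S'+S),$$
where scalars and vectors are read as diagonal matrices. The Bregman divergence of $\psi$ is $D_\psi(a,b)=\psi(a)-\psi(b)-\langle\nabla\psi(b),a-b\rangle$. We count real arithmetic operations, including $\exp$ and $\ln$.

## 2 Problem Setting and Applications

### 2.1 Smooth Problems with Nonnegative Coupling

**Assumption 1.** In (1), $\mathcal X=\{x\in\mathbb R^n_+:\langle\mathbf 1,x\rangle\le1\}$, $\mathcal Y=\{y\in\mathbb R^m_+:\langle\mathbf 1,y\rangle\le1\}$, and $A\ge0$. On these sets $f$ and $h$ are convex and $L$-smooth with respect to $\|\cdot\|_1$, and $\|\nabla f\|_\infty,\|\nabla h\|_\infty\le G$ for some $G>0$.

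Other radii reduce to this case by scaling. A typical instance is utility maximization, where $-f$ is a concave utility, $Ax$ lists the loads on the resources, and $y$ lists their prices.

### 2.2 Mixed Packing and Covering

Let $P_1,\dots,P_n$ be positive semidefinite $m_1\times m_1$ matrices, let $C\in\mathbb R_+^{m_2\times n}$, and put $m=m_1+m_2$. Write $Px=\sum_jx_jP_j$ and $(P^*Y)_j=\langle P_j,Y\rangle$. We consider the problem
$$\text{find }x\ge0\quad\text{with}\quad Px\preceq I,\qquad Cx\ge\mathbf 1.\tag{3}$$
Diagonal $P_j$ give (2). Examples include fractional set cover, hypergraph matching, load balancing on unrelated machines, and nonnegative solutions of nonnegative linear systems.

An *$\varepsilon$-solution* is an $x\ge0$ with $Px\preceq(1+\varepsilon)I$ and $Cx\ge(1-\varepsilon)\mathbf 1$. A *certificate* is a pair $Y\succeq0$, $z\ge0$ with
$$C^\top z\le P^*Y,\qquad\langle\mathbf 1,z\rangle>\operatorname{tr}Y.\tag{4}$$
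A certificate proves infeasibility, because a solution of (3) would give $\langle\mathbf 1,z\rangle\le\langle z,Cx\rangle\le\langle Y,Px\rangle\le\operatorname{tr}Y$.

Put $B=2n/\varepsilon$. We preprocess (3) with $O(1)$ products.

1. Give the variables with $P_j=0$ a large value, and remove them together with the covering rows in which they occur. Rescale the other variables so that $\operatorname{tr}P_j=1$.
2. Reserve the vector $\mathbf 1/B$, to be added to the output. It adds at most $(\varepsilon/2)I$ to $Px$, and it satisfies every row with $(C\mathbf 1)_k>B$. Remove those rows.
3. Remove the variables whose remaining column of $C$ is zero.

If no covering row remains, we are done. If a remaining row $k$ is zero, then $(0,e_k)$ is a certificate. A certificate for the reduced problem extends by zeros to the original one. We may therefore assume the following, provided that we achieve packing error $\varepsilon/2$.

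**Assumption 2.** $m_1,m_2\ge1$, $\ P^*I=\mathbf 1$, $\ C\mathbf 1\le B\mathbf 1$, and $C$ has no zero column.

## 3 Building Blocks for our Method

### 3.1 Implicit Multiplicative Steps

Suppose the primal player answers prices $y$ with $x\,e^{-\eta A^\top y}$. The exponent can be arbitrarily negative, but a coordinate with a very negative exponent is almost zero and no longer matters. The next lemma makes this precise. It shows that the sensitivity of the answer is governed by the current load $\eta Ax$ rather than by $\|A\|$.

**Lemma 1.** Let $c_j\ge0$, $M_j\succeq0$ and $\psi(S)=\sum_jc_je^{-\langle M_j,S\rangle}$. For all $S,S'\succ0$,
$$0\le D_\psi(S',S)\le\Big\|\sum_jc_jM_j\Big\|\,\mathrm{KL}(S'\|S).$$

The proof is in Appendix B.

### 3.2 Self-Limiting Loads

For intuition, consider the predator–prey flow $\dot x=x(\mathbf 1-A^\top y)$, $\dot y=y(Ax-\mathbf 1)$. Since $A\ge0$, the vector $x$ grows at rate at most one. A load that equals $W$ now was therefore at least $W/e$ throughout the last unit of time. During that time its price grew by a factor $e^{W/e-1}$ or more. If prices stay in a polynomial range, $W$ must be logarithmic. Lemmas 3 and 4 prove discrete versions of this statement.

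### 3.3 High-Water Marks

In a mixed problem, $x_j$ is rewarded at rate $(C^\top z)_j$, where $z$ holds the covering prices. This reward has no fixed scale. To bound the growth of $x_j$, we divide its step by $(C^\top w)_j$, where $w\ge z$ is a nondecreasing auxiliary variable. Raising $w$ changes the primal geometry, which has a cost in the analysis. We pay for it by moving half of every new record from $z$ to $w$.

**Lemma 2.** Let $0<z\le w$, $c\ge0$ and $0<\eta\le\frac12$ be scalars. Put
$$\tilde z=\frac z{1+\eta(c-1)},\qquad r=\tfrac12(\tilde z-w)_+,\qquad z'=\tilde z-r,\qquad w'=w+r.$$
Then:

- (a) $\tilde z\le2w$ and $0<z'\le w'\le2w$;
- (b) $z'+w'=z+w+\eta\tilde z(1-c)$;
- (c) $\ln(z'w')\ge\ln(zw)+\eta(1-c)$;
- (d) $r\le\eta\tilde z/2$, and $r>0$ only if $c<1$.

The proof is in Appendix B.

## 4 Self-Limiting Primal-Dual Method

In both versions of the method, the packing prices take an extragradient step and the primal variable answers the predicted prices. Let $\Pi(v)=v/\max(1,\langle\mathbf 1,v\rangle)$.

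**Algorithm 1 (SLPD for problem (1)).** The parameters are $T$ and $\lambda$. Initialize
$$x_0=\bar x_0=\frac{G}{n(G+\|A\|)}\mathbf 1,\qquad y_0=\bar y_0=\mathbf 1/m,\qquad\delta=\frac1{2T}.$$
For $t=1,\dots,T$, with $\eta_t=\lambda t$ and $\alpha=2/(t+1)$:

1. Compute $g_t=\nabla f((1-\alpha)\bar x_{t-1}+\alpha x_{t-1})$ and $g'_t=\nabla h((1-\alpha)\bar y_{t-1}+\alpha y_{t-1})$.
2. Define the maps $\mathsf x(y)=\Pi(x_{t-1}e^{-\eta_t(g_t+A^\top y)})$ and $\mathsf y(x)=\Pi(y_{t-1}e^{\eta_t(Ax-g'_t)})$.
3. Compute $\hat x_t=\mathsf x(y_{t-1})$, $\ \tilde y_t=\mathsf y(\hat x_t)$, $\ x_t=\mathsf x(\tilde y_t)$ and $y_t^+=\mathsf y(x_t)$.
4. Set $y_t=(1-\delta)y_t^++\delta\mathbf 1/m$ and $(\bar x_t,\bar y_t)=(1-\alpha)(\bar x_{t-1},\bar y_{t-1})+\alpha(x_t,\tilde y_t)$.

Return $(\bar x_T,\bar y_T)$.

**Algorithm 2 (SLPD for problem (3)).** The parameters are $T,\theta,\eta,R,\delta$. Initialize $x_0=\delta\mathbf 1$, $Y_0=I$ and $z_0=w_0=\mathbf 1$. For $s=0,\dots,T-1$:

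1. With $d_s=C^\top w_s$, define the maps
$$\mathsf x(Y,z)=x_s\,e^{\theta(C^\top z-P^*Y)/d_s},\qquad\mathsf Y(x)=\exp\big(\ln Y_s+\eta(Px-I)\big),\qquad\mathsf z(x)=\frac{z_s}{\mathbf 1+\eta(Cx-\mathbf 1)}.$$
2. Predict: $\hat z_s=\mathsf z(x_s)$ and $\hat x_s=\mathsf x(Y_s,\hat z_s)$.
3. Play: $\tilde Y_s=\mathsf Y(\hat x_s)$, $\ \tilde x_s=\mathsf x(\tilde Y_s,\hat z_s)$ and $\tilde z_s=\mathsf z(\tilde x_s)$.
4. Correct: $x_s^+=\mathsf x(\tilde Y_s,\tilde z_s)$ and $Y_s^+=\mathsf Y(\tilde x_s)$.
5. Apply floors: $x_{s+1}=\max(x_s^+,\delta\mathbf 1)$ and $Y_{s+1}=Y_s^++I$.
6. Update the marks: $r_s=\frac12(\tilde z_s-w_s)_+$, $\ z_{s+1}=\tilde z_s-r_s$ and $w_{s+1}=w_s+r_s$.
7. Put $t=s+1$. If $\operatorname{tr}Y_t+\langle\mathbf 1,w_t\rangle>R$, stop and return
$$Y^\star=\eta\sum_{l<t}\tilde Y_l+\frac{mB}4I,\qquad z^\star=\eta\sum_{l<t}\tilde z_l-\frac14(w_t-\mathbf 1).$$

If step 7 never stops the loop, return $\bar x=\frac1T\sum_{s<T}\tilde x_s$.

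An iteration of Algorithm 2 uses nine products with $P$, $P^*$, $C$ or $C^\top$. In the semidefinite case it also uses two matrix exponentials and one matrix logarithm. For linear programs all matrices $Y$ are diagonal.

## 5 Convergence Analysis

**Smooth Case.** With a nonnegative coupling, the width enters only through a logarithm.

**Theorem 1.** Under Assumption 1, let
$$\Lambda=\big\lceil10+\ln\big(2mnT(1+\|A\|/G)\big)\big\rceil,\qquad\lambda=(8L+64\Lambda GT)^{-1}.$$
The output of Algorithm 1 satisfies
$$\max_{y\in\mathcal Y}\phi(\bar x_T,y)-\min_{x\in\mathcal X}\phi(x,\bar y_T)\le\frac{16\Lambda L}{T^2}+\frac{128\Lambda^2G}{T}.$$

The proof is in Appendix C. Any upper bound on $\|A\|$, such as $\|A\mathbf 1\|_\infty$, can be used in its place.

**Mixed Packing–Covering Case.** Here the bound does not depend on the entries of the data at all.

**Theorem 2.** Let $0<\varepsilon<1$, and set
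$$\Lambda=\lceil40+6\ln(mB)\rceil,\qquad\theta=\frac1{16\Lambda},\qquad\eta=\frac1{64\Lambda^2},$$
$$T=\Big\lceil\frac{128\Lambda^3}\varepsilon\Big\rceil,\qquad R=150\Lambda^3m^2B,\qquad\delta=\frac1{BR}.$$
Under Assumption 2, Algorithm 2 returns either a certificate (4) or a point $\bar x\ge0$ with $P\bar x\preceq(1+\varepsilon/2)I$ and $C\bar x\ge(1-\varepsilon)\mathbf 1$.

Hence, for every instance of (3), an $\varepsilon$-solution or a certificate is found deterministically in $O(\varepsilon^{-1}\log^3(mn/\varepsilon))$ iterations.

The proof is in Appendix D. For a linear program, let $N$ be the number of nonzeros plus $m+n$. An iteration then takes $O(N)$ work and $O(\log N)$ depth.

**Corollary 1.** Let $c\ge0$ be nonzero and let every $P_j$ be nonzero. In $\widetilde O(1/\varepsilon)$ iterations one can compute feasible solutions of
$$\max\{\langle c,x\rangle:Px\preceq I,\ x\ge0\}\qquad\text{and}\qquad\min\{\operatorname{tr}Y:P^*Y\ge c,\ Y\succeq0\}$$
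whose values are within a factor $1+O(\varepsilon)$.

*Proof.* Let $v_0=\max_jc_j/\operatorname{tr}P_j$. The best of the vectors $e_j/\operatorname{tr}P_j$ and the matrix $v_0I$ are feasible, with values $v_0$ and $m_1v_0$. Apply Theorem 2 with the single covering row $c^\top/v$. An $\varepsilon$-solution scales to a packing solution of value at least $v(1-\varepsilon)/(1+\varepsilon)$. A certificate $(Y,z)$ gives the covering solution $vY/z$, of value less than $v$. Bisect on $\ln v$. ∎

**Lower Bound.** A *query* to $C$ returns $(Cx,C^\top z)$ for arbitrary real vectors $x,z$. Computation between queries is unrestricted.

**Theorem 3.** Let $T\ge1$ and $\varepsilon\le1/(24(T+2))$. For every randomized algorithm that makes at most $T$ queries, there is a feasible instance of (2) on which it returns an $\varepsilon$-solution with probability less than $1/2$. The instance has size polynomial in $T$ and a single, known packing row.

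The proof is in Appendix E. It also shows that the term $G/T$ in Theorem 1 is optimal up to logarithms when $\|A\|$ is unrestricted.

## 6 Conclusion

For packing and covering couplings, acceleration and width-independence are compatible, and the matrix–vector complexity is $\widetilde\Theta(1/\varepsilon)$. We have not determined the optimal power of the logarithm, and we have not tested the method numerically. The analysis allows a semidefinite packing constraint but needs scalar covering constraints. Semidefinite covering constraints are left open.

## Appendix A: Standard Results

**Fact 1** (data processing [Lin75]). If $E_j\succeq0$, $\sum_jE_j=I$ and $S,S'\succ0$, then
$$\sum_j\mathrm{KL}\big(\langle E_j,S'\rangle\,\|\,\langle E_j,S\rangle\big)\le\mathrm{KL}(S'\|S).$$
All terms are nonnegative, so this also holds if $\sum_jE_j\preceq I$. For diagonal matrices it is the log-sum inequality.

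**Fact 2** ([CST21]). If $0\le D_\psi\le\omega\,\mathrm{KL}$, then
$$\langle\nabla\psi(S_0)-\nabla\psi(S_1),S_2-S_1\rangle\le\omega\,\mathrm{KL}(S_2\|S_1)+\omega\,\mathrm{KL}(S_1\|S_0).$$
Indeed, the left side equals $D_\psi(S_2,S_1)+D_\psi(S_1,S_0)-D_\psi(S_2,S_0)$.

**Fact 3.** For positive scalars, Taylor's formula gives $\mathrm{KL}(a\|b)\ge\frac{(a-b)^2}{2(a+b)}$. By Cauchy–Schwarz, $\mathrm{KL}(a\|b)\ge\frac14\|a-b\|_1^2$ for positive vectors of mass at most one.

**Fact 4** (mirror descent lemma). If $v>0$ and $v^+=\Pi(ve^a)$, then every $u\ge0$ of mass at most one satisfies
$$\langle a,u-v^+\rangle\le\mathrm{KL}(u\|v)-\mathrm{KL}(u\|v^+)-\mathrm{KL}(v^+\|v).$$

**Fact 5.** Suppose a Gaussian vector with covariance $\sigma^2I$ is observed through finitely many adaptively chosen linear functionals, with an adaptive stopping rule. Let $\mathcal M$ be their span. If its means under two laws $\mathbb P$ and $\mathbb Q$ differ by $S$, the relative entropy between the laws of the observations is $\mathbb E_{\mathbb P}\|\mathrm{proj}_{\mathcal M}S\|_2^2/(2\sigma^2)$.

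To see this, orthonormalize the functionals as they are chosen. Each new observation is conditionally Gaussian with variance $\sigma^2$, and the chain rule gives the formula.

## Appendix B: Supporting Results

**Proof of Lemma 1.** The function $\psi$ is convex, so $D_\psi\ge0$. Discard the terms with $c_jM_j=0$. Put $\omega=\|\sum_jc_jM_j\|$ and $E_j=c_jM_j/\omega$, so that $\sum_jE_j\preceq I$.

For $b>0$ we have $(e^{-b})''=e^{-b}\le1/b=(b\ln b)''$. Hence the Bregman divergence of $e^{-b}$ is at most the scalar relative entropy. By homogeneity and Fact 1,
$$D_\psi(S',S)\le\sum_jc_j\,\mathrm{KL}\big(\langle M_j,S'\rangle\|\langle M_j,S\rangle\big)=\omega\sum_j\mathrm{KL}\big(\langle E_j,S'\rangle\|\langle E_j,S\rangle\big)\le\omega\,\mathrm{KL}(S'\|S).\qquad∎$$

**Proof of Lemma 2.** We have $\tilde z\le2z\le2w$ and $\tilde z-z=\eta\tilde z(1-c)$. If $r=0$, then $(z',w')=(\tilde z,w)$ with $\tilde z\le w$. Otherwise $z'=w'=(\tilde z+w)/2$. This gives (a) and (b).

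In both cases $z'w'\ge\tilde zw$, so (c) follows from $\ln(1+a)\le a$. Finally, $2r\le(\tilde z-z)_+=\eta\tilde z(1-c)_+$, which gives (d). ∎

## Appendix C: Guarantee for the Smooth Problem

Use the parameters of Theorem 1 and put $\tau=16\Lambda$. Then $\eta_tG\le1/(4\tau)$ for all $t\le T$. Since $A\ge0$ and $\Pi$ never increases a coordinate, in iteration $t$ we have
$$\mathsf x(y)\le e^{1/(4\tau)}x_{t-1}\qquad\text{for all }y\ge0.\tag{5}$$

**Lemma 3.** $\eta_t\|Ax_{t-1}\|_\infty\le\frac14$ for $1\le t\le T$.

*Proof.* If $t\le2\tau$, then (5) gives $x_{t-1}\le2x_0$. Since $\|Ax_0\|_\infty\le G$, the claim follows.

Let $t>2\tau$, and assume the claim for all earlier iterations. Consider the window $s=t-\tau,\dots,t-1$. By (5) and the induction hypothesis, the exponents in the updates of $\tilde y_s$ and $y_s^+$ lie in $[-\frac14,\frac34]$. Hence $\tilde y_s\ge y_{s-1}/e$.

Let $N_s\ge1$ be the divisor that $\Pi$ uses to compute $y_s^+$. From $e^a\le1+2a$ on $[0,1]$,
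$$\ln N_s\le2\eta_s\big(\langle y_{s-1},Ax_s\rangle+G\big)\le6\eta_s\langle\tilde y_s,Ax_s\rangle+2\eta_sG.$$
The primal update and $e^a\ge1+a$ give $x_{s-1}\ge x_s\big(\mathbf 1+\eta_s(A^\top\tilde y_s-G\mathbf 1)\big)$. Summing the coordinates,
$$\eta_s\langle\tilde y_s,Ax_s\rangle\le\langle\mathbf 1,x_{s-1}-x_s\rangle+\eta_sG.$$
Over the window, the right sides add up to at most $5/4$. Therefore $\sum_s\ln N_s\le8$.

Fix a row $i$. Since $\ln(1-\delta)\ge-1/T$,
$$\ln y_{s,i}-\ln y_{s-1,i}\ge\eta_s(Ax_s)_i-\eta_sG-\ln N_s-1/T.$$
Every iterate $y_{s,i}$ lies in $[1/(2mT),1]$, so summing over the window gives
$$\sum_s\eta_s(Ax_s)_i\le\ln(2mT)+10\le\Lambda.$$
In the window, $\eta_s\ge\eta_t/2$, and $x_s\ge x_{t-1}/2$ by (5). Thus $\eta_t(Ax_{t-1})_i\le4\Lambda/\tau=\frac14$. ∎

**Proof of Theorem 1.** Fix $t$, and let $u=x_{t-1}e^{-\eta_tg_t}\le2x_{t-1}$. Define
$$\psi_0(y)=\sum_ju_je^{-\eta_t(A^\top y)_j},\qquad\psi(y)=\min_{\nu\ge0}\big\{\nu+e^{-\nu}\psi_0(y)\big\}.$$
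The function $\psi$ is convex, being a partial minimum of a jointly convex function. Explicitly, $\psi=\chi\circ\psi_0$, where $\chi(a)=a$ for $a\le1$ and $\chi(a)=1+\ln a$ for $a>1$. Hence $\nabla\psi(y)=-\eta_tA\,\mathsf x(y)$.

Since $\chi$ is concave with slope in $(0,1]$, we have $D_\psi\le D_{\psi_0}$. Lemmas 1 and 3 then give
$$0\le D_\psi\le\eta_t\|Au\|_\infty\,\mathrm{KL}\le\tfrac12\mathrm{KL}.$$

Fix $(x,y)\in\mathcal X\times\mathcal Y$. Fact 4, applied twice, and Fact 2 give
$$\begin{aligned}
\eta_t\langle Ax_t-g_t',y-y_t^+\rangle&\le\mathrm{KL}(y\|y_{t-1})-\mathrm{KL}(y\|y_t^+)-\mathrm{KL}(y_t^+\|y_{t-1}),\\
\eta_t\langle A\hat x_t-g_t',y_t^+-\tilde y_t\rangle&\le\mathrm{KL}(y_t^+\|y_{t-1})-\mathrm{KL}(y_t^+\|\tilde y_t)-\mathrm{KL}(\tilde y_t\|y_{t-1}),\\
\eta_t\langle A(x_t-\hat x_t),y_t^+-\tilde y_t\rangle&\le\tfrac12\mathrm{KL}(y_t^+\|\tilde y_t)+\tfrac12\mathrm{KL}(\tilde y_t\|y_{t-1}).
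\end{aligned}$$
Step 4 ensures $y_t\ge(1-\delta)y_t^+$ and adds at most $\delta$ to the mass, so $\mathrm{KL}(y\|y_t)\le\mathrm{KL}(y\|y_t^+)+3\delta$. Adding the three lines and using Fact 3,
$$\eta_t\langle Ax_t-g_t',y-\tilde y_t\rangle\le\mathrm{KL}(y\|y_{t-1})-\mathrm{KL}(y\|y_t)+3\delta-\tfrac18\|\tilde y_t-y_{t-1}\|_1^2.\tag{6}$$
For the primal step, Facts 3 and 4 give
$$\eta_t\langle g_t+A^\top\tilde y_t,x_t-x\rangle\le\mathrm{KL}(x\|x_{t-1})-\mathrm{KL}(x\|x_t)-\tfrac14\|x_t-x_{t-1}\|_1^2.\tag{7}$$

Let $\sigma_t=\lambda t(t+1)/2$. Then $\alpha=\eta_t/\sigma_t$ and $\sigma_t\alpha^2/2\le\lambda$. The point $\bar x_t$ differs by $\alpha(x_t-x_{t-1})$ from the point where $g_t$ is computed. Smoothness and convexity at the latter point give
$$\sigma_tf(\bar x_t)\le\sigma_{t-1}f(\bar x_{t-1})+\eta_t\big[f(x)+\langle g_t,x_t-x\rangle\big]+\lambda L\|x_t-x_{t-1}\|_1^2.$$
In the same way,
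$$\sigma_th(\bar y_t)\le\sigma_{t-1}h(\bar y_{t-1})+\eta_t\big[h(y)+\langle g'_t,\tilde y_t-y\rangle\big]+\lambda L\|\tilde y_t-y_{t-1}\|_1^2.$$

Add these two inequalities to (6) and (7), use $\lambda L\le\frac18$, and sum over $t$. Since $\sigma_T(\bar x_T,\bar y_T)=\sum_t\eta_t(x_t,\tilde y_t)$,
$$\sigma_T\big[\phi(\bar x_T,y)-\phi(x,\bar y_T)\big]\le\mathrm{KL}(x\|x_0)+\mathrm{KL}(y\|y_0)+\tfrac32\le\ln\big(mn(1+\|A\|/G)\big)+\tfrac72\le\Lambda.$$
Dividing by $\sigma_T\ge\lambda T^2/2$ proves the theorem. ∎

## Appendix D: Guarantee for the Mixed Problem

Use the parameters of Theorem 2 and put $\kappa=\eta/\theta=1/(4\Lambda)$. We first record that
$$R\le\frac m{\eta\delta}\le9600\,\Lambda^5(mB)^3\le e^\Lambda.\tag{8}$$
The last step uses $\ln9600<10$, $\ 5\ln\Lambda\le\Lambda/2+7$ and $3\ln(mB)\le\Lambda/2-20$.

By Lemma 2(a), $z_s\le w_s$ and $\hat z_s,\tilde z_s\le2w_s$. So the entries of $\theta C^\top\hat z_s/d_s$ and $\theta C^\top\tilde z_s/d_s$ lie in $[0,2\theta]$. Since $x_s\ge\delta\mathbf 1$ and $P^*\tilde Y_s\ge0$, it follows that
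$$x_{s+1}\le e^{2\theta}x_s,\qquad e^{-2\theta}\tilde x_s\le x_s^+\le e^{2\theta}\tilde x_s.\tag{9}$$
Moreover, $Y_s\succeq I$ and
$$\ln Y_{s+1}\succeq\ln Y_s^+=\ln Y_s+\eta(P\tilde x_s-I).\tag{10}$$

**Lemma 4.** If $\operatorname{tr}Y_t\le R$, then $\eta\|Px_t\|\le\frac12$.

*Proof.* Let $\tau=8\Lambda=1/(2\theta)$. Note that $\|P(\delta\mathbf 1)\|\le\delta n\le1$. If $t<\tau$, then (9) gives $x_t\le e\delta\mathbf 1$, and the claim holds.

Otherwise, let $t-\tau\le s<t$. By (9),
$$\tilde x_s\ge e^{-2\theta}(x_{s+1}-\delta\mathbf 1)\ge e^{-1}x_t-\delta\mathbf 1.$$
Sum (10) over these $s$. Using (8) and $\ln Y_{t-\tau}\succeq0$,
$$\Lambda I\succeq\ln Y_t\succeq\eta\tau\big(e^{-1}Px_t-2I\big).$$
Hence $\eta\|Px_t\|\le e(\frac18+2\eta)\le\frac12$. ∎

**Lemma 5.** If $\eta\|Px_s\|\le\frac12$, then
$$\operatorname{tr}(Y_s^+-Y_s)\le\eta\langle\tilde Y_s,P\tilde x_s-I\rangle,\tag{11}$$
$$\kappa\langle d_s,x_s^+-x_s\rangle\le\eta\langle\tilde x_s,C^\top\tilde z_s-P^*\tilde Y_s\rangle.\tag{12}$$

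*Proof.* We drop the index $s$.

*Inequality (11).* The left side minus the right side equals $\mathrm{KL}(\tilde Y\|Y^+)-\mathrm{KL}(\tilde Y\|Y)$. Let $u=x\,e^{\theta C^\top\hat z/d}\le2x$, and define
$$\psi(S)=\kappa\sum_jd_ju_j\,e^{-\theta\langle P_j,S\rangle/d_j}.$$
Then $\nabla\psi(S)=-\eta P\,\mathsf x(S,\hat z)$, and Lemma 1 gives $0\le D_\psi\le\eta\|Pu\|\,\mathrm{KL}\le\mathrm{KL}$. We also have
$$\ln Y^+-\ln\tilde Y=\eta P(\tilde x-\hat x)=\nabla\psi(Y)-\nabla\psi(\tilde Y).$$
Therefore, by Fact 2,
$$\mathrm{KL}(\tilde Y\|Y^+)+\mathrm{KL}(Y^+\|\tilde Y)=\langle\ln Y^+-\ln\tilde Y,\,Y^+-\tilde Y\rangle\le\mathrm{KL}(Y^+\|\tilde Y)+\mathrm{KL}(\tilde Y\|Y).$$
This proves (11).

*Inequality (12).* Put
$$V^+=\sum_jd_j\,\mathrm{KL}(\tilde x_j\|x_j^+),\qquad V=\sum_jd_j\,\mathrm{KL}(\tilde x_j\|x_j).$$
The left side of (12) minus its right side equals $\kappa(V^+-V)$.

We have $x^+=\tilde xe^a$ with $a=\theta C^\top(\tilde z-\hat z)/d$ and $|a_j|\le1$. Hence $\mathrm{KL}(\tilde x_j\|x_j^+)=\tilde x_j(e^{a_j}-1-a_j)\le\tilde x_ja_j^2$. By Cauchy–Schwarz and $C^\top z\le d$,
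$$\big(C^\top(\tilde z-\hat z)\big)_j^2\le d_j\sum_kC_{kj}\frac{(\tilde z_k-\hat z_k)^2}{z_k}.$$

Write $c=Cx$, $\ \tilde c=C\tilde x$ and $q_k=(1-\eta+\eta c_k)(1-\eta+\eta\tilde c_k)$. Then $\tilde z_k-\hat z_k=\eta z_k(c_k-\tilde c_k)/q_k$, so
$$V^+\le\theta^2\sum_k\tilde c_k\frac{(\tilde z_k-\hat z_k)^2}{z_k}=\theta^2\sum_kz_k\frac{\eta^2\tilde c_k(c_k-\tilde c_k)^2}{q_k^2}.$$
Cauchy–Schwarz and Fact 3 give
$$(c_k-\tilde c_k)^2\le2(c_k+\tilde c_k)\sum_jC_{kj}\,\mathrm{KL}(\tilde x_j\|x_j).$$
Finally, $q_k\ge\eta(c_k+\tilde c_k)/2$, so $\eta^2\tilde c_k(c_k+\tilde c_k)\le4q_k^2$. Altogether,
$$V^+\le8\theta^2\sum_j(C^\top z)_j\,\mathrm{KL}(\tilde x_j\|x_j)\le8\theta^2V\le V.\qquad∎$$

**Proof of Theorem 2.**

*Case 1: step 7 never stops the loop.* Then $Y_T\preceq RI$ and $z_T\le w_T\le R\mathbf 1$. Sum (10) and Lemma 2(c) over $s$. By (8),
$$\eta T(P\bar x-I)\preceq\Lambda I,\qquad\eta T(\mathbf 1-C\bar x)\le2\Lambda\mathbf 1.$$
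Since $\eta T\ge2\Lambda/\varepsilon$, the point $\bar x$ has the stated accuracy.

*Case 2: step 7 stops the loop at time $t\le T$.* For all $s<t$ we have $\operatorname{tr}Y_s+\langle\mathbf 1,w_s\rangle\le R$, so Lemmas 4 and 5 apply. Put
$$\mathbf Y=\eta\sum_{s<t}\tilde Y_s,\qquad\mathbf z=\eta\sum_{s<t}\tilde z_s.$$
We check the three properties of a certificate.

*Signs.* Clearly $Y^\star\succeq0$. By Lemma 2(d), $w_t-\mathbf 1=\sum_{s<t}r_s\le\mathbf z/2$. Hence $z^\star\ge0$.

*The first inequality in (4).* Fix $j$, and let $\ell_s=\ln(x_{s,j}/\delta)\ge0$. By (9), Assumption 2 and Lemma 4,
$$x_{t,j}\le2\langle\mathbf 1,x_{t-1}\rangle=2\operatorname{tr}(Px_{t-1})\le m/\eta.$$
So $\ell_t\le\Lambda$ by (8). The weights $d_{s,j}$ are nondecreasing in $s$, and $x_s^+\le x_{s+1}$. Summation by parts gives
$$(C^\top\mathbf z-P^*\mathbf Y)_j=\kappa\sum_{s<t}d_{s,j}\ln\frac{x^+_{s,j}}{x_{s,j}}\le\kappa\sum_{s<t}d_{s,j}(\ell_{s+1}-\ell_s)\le\kappa\,d_{t,j}\,\ell_t\le\tfrac14(C^\top w_t)_j.$$
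Since $C^\top\mathbf 1\le mB\mathbf 1$ and $P^*I=\mathbf 1$, we conclude that
$$C^\top z^\star\le P^*\mathbf Y+\tfrac14C^\top\mathbf 1\le P^*Y^\star.$$

*The second inequality in (4).* Consider the potential
$$\Phi_s=\operatorname{tr}Y_s+\langle\mathbf 1,z_s+w_s\rangle+\kappa\langle d_s,x_s\rangle.$$
Initially $\Phi_0\le m_1+2m_2+m_2/R\le2m$.

If $r_{s,k}>0$, then $(C\tilde x_s)_k<1$ by Lemma 2(d), and so $(Cx_s^+)_k\le2$ by (9). By Lemma 2(a), $\delta\langle w_{s+1},C\mathbf 1\rangle\le2\delta RB=2$. Since $x_{s+1}\le x_s^++\delta\mathbf 1$, these two bounds give
$$\langle d_{s+1},x_{s+1}\rangle\le\langle d_s,x_s^+\rangle+2\langle\mathbf 1,r_s\rangle+2.$$
Combine this with (11), (12), Lemma 2(b) and $\operatorname{tr}Y_{s+1}=\operatorname{tr}Y_s^++m_1$. The terms containing $P$ and $C$ cancel, leaving
$$\Phi_{s+1}-\Phi_s\le\eta\big(\langle\mathbf 1,\tilde z_s\rangle-\operatorname{tr}\tilde Y_s\big)+2\kappa\langle\mathbf 1,r_s\rangle+m.$$
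Sum over $s<t$, and use $\Phi_t\ge\operatorname{tr}Y_t+\langle\mathbf 1,w_t\rangle$ and $2\kappa\le\frac14$:
$$\langle\mathbf 1,\mathbf z\rangle-\operatorname{tr}\mathbf Y\ge\operatorname{tr}Y_t+\tfrac34\langle\mathbf 1,w_t\rangle-m(T+2).$$
By the stopping condition,
$$\langle\mathbf 1,z^\star\rangle-\operatorname{tr}Y^\star\ge\operatorname{tr}Y_t+\tfrac12\langle\mathbf 1,w_t\rangle-m(T+2)-\frac{m^2B}4>\frac R2-m(T+2)-\frac{m^2B}4.$$
The last expression is positive, because $T+2\le64\Lambda^3B+3$ and $R/2=75\Lambda^3m^2B$.

The statement for arbitrary instances follows from the preprocessing in Section 2.2. ∎

## Appendix E: Proof of the Lower Bound

**The instance.** Let $K=T+1$ and $D=\lceil c_0K^{11}\rceil$, where $c_0$ is a large absolute constant. Put
$$\rho=\frac1{24(K+1)},\qquad\sigma=\frac\rho{\sqrt{8\ln D}},\qquad\gamma=D^{-1/2}.$$
Note that $\varepsilon\le\rho$.

Let $j_0=1$, and draw $j_1,\dots,j_K$ independently and uniformly from $\{1,\dots,D\}$. Let $W_1,\dots,W_K$ be independent $D\times D$ standard Gaussian matrices, and set
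$$H_k=e_{j_{k-1}}e_{j_k}^\top+\rho\,\mathbf 1\mathbf 1^\top+\sigma W_k.$$
We call the first summand the $k$-th *spike*.

The variables are $x_0,\dots,x_K\in\mathbb R_+^D$, with masses $\mu_k=\langle\mathbf 1,x_k\rangle$. The packing row is $\frac1{K+1}\sum_k\mu_k\le1$. The covering rows are
$$x_{0,1}\ge1,\qquad\mu_K\ge1,\qquad\mu_{k-1}-x_{k-1,i}+(H_kx_k)_i\ge1\quad(1\le k\le K,\ 1\le i\le D).$$

Call the instance *valid* if every entry of every $\sigma W_k$ is at most $\rho$ in absolute value. This fails with probability at most $2K/D^2$. A valid instance has nonnegative coefficients, and $x_k=e_{j_k}$ is feasible for it.

**An $\varepsilon$-solution reveals $j_K$.** Take an $\varepsilon$-solution of a valid instance, and put $\xi_k=x_{k,j_k}$. Then $\xi_0\ge1-\varepsilon$, and row $(k,j_{k-1})$ gives
$$\xi_k\ge\xi_{k-1}+1-\varepsilon-\mu_{k-1}-2\rho\mu_k.$$
Summing over $k$ and using the packing row,
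$$\xi_K\ge\mu_K+(K+1)\big[(1-\varepsilon)-(1+2\rho)(1+\varepsilon)\big]\ge\mu_K-\tfrac14.$$
Since $\mu_K>\frac12$, the largest coordinate of $x_K$ has index $j_K$.

**$T$ queries do not reveal $j_K$.** Fix the algorithm's random bits, and extend it arbitrarily to invalid instances. Each round reveals $H_ku_k$ and $H_k^\top v_k$ for $k=1,\dots,K$, where the algorithm chooses the $2K$ vectors $u_k,v_k\in\mathbb R^D$. Add a round $K=T+1$ whose only vector is $e_{\hat\jmath}$, where $\hat\jmath$ indexes a largest coordinate of the output $x_K$.

Let $U_t$ be the span of all vectors chosen in rounds $1,\dots,t$. Its dimension is at most $2K^2$. Call round $t$ *lucky* if
$$\|\mathrm{proj}_{U_t}e_{j_l}\|_2^2>\gamma\quad\text{for some }l\ge t.$$
If $\hat\jmath=j_K$, then round $K$ is lucky. Let $E_t$ be the event that $t$ is the first lucky round.

Fix $t$. Let $\mathbb P$ be the true law, and let $\mathbb Q$ be the law with spikes $t,\dots,K$ removed. Under $\mathbb Q$, the subspace $U_t$ is independent of $j_t,\dots,j_K$. Markov's inequality and a union bound give
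$$\mathbb Q(E_t)\le\frac{2K^3}{D\gamma}.$$

Now condition on all the indices. Stop the interaction just before answering round $t$ or the first lucky round, whichever comes first. The stopped transcript determines whether $E_t$ occurs.

If no round was answered, the stopped transcript is empty. Otherwise, let $s\le t-1$ be the last answered round. All functionals observed in each block lie in
$$U_s\otimes\mathbb R^D+\mathbb R^D\otimes U_s.$$
The removed spikes involve only indices $j_l$ with $l\ge t-1\ge s$, and round $s$ is not lucky. So the projection of each removed spike onto this subspace has squared Frobenius norm at most $1-(1-\gamma)^2\le2\gamma$.

By Fact 5, the relative entropy between the laws of the stopped transcript is at most $K\gamma/\sigma^2$. Pinsker's inequality gives
$$\mathbb P(E_t)\le\frac{2K^3}{D\gamma}+\sqrt{\frac{K\gamma}{2\sigma^2}}.$$
Sum over $t\le K$. The probability that the instance is invalid or that $\hat\jmath=j_K$ is at most
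$$\frac{2K}{D^2}+\frac{2K^4}{\sqrt D}+O\Big(\frac{K^{5/2}\sqrt{\ln D}}{D^{1/4}}\Big)\le\frac1{10}$$
when $c_0$ is large enough. Averaging over the random bits, there is a valid instance on which the algorithm succeeds with probability at most $1/9$. This proves Theorem 3. ∎

**Consequence for Theorem 1.** For a valid instance, consider
$$\min_z\max_{x'}\ -\langle\mathbf 1,z\rangle+(K+1)\langle z,Cx'\rangle$$
over nonnegative vectors of mass at most one. This problem satisfies Assumption 1 with $L=0$ and $G=1$, and its value is zero. If $(z,x')$ has gap at most $\varepsilon$, then $(K+1)x'$ is an $\varepsilon$-solution. By scaling, $\Omega(G/\varepsilon)$ queries are necessary under Assumption 1.
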